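\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,stmaryrd,hyperref}
\usepackage[margin=2.3cm]{geometry}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[Theorem]{Definition}
\newtheorem{remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
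\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\sW}{\mathsf{W}}
\newcommand{\tW}{\widetilde{\mathsf{W}}}
\newcommand{\Br}{\mathsf{Bar}}
\newcommand{\oL}{\overline{\Lambda}}
\newcommand{\Vac}{\mathrm{Vac}}
\newcommand{\Eff}{\mathrm{Eff}}
\newcommand{\Cone}{\mathrm{Cone}}
\newcommand{\Flat}{\mathrm{Flat}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\ev}{\mathrm{ev}}

\begin{document}

\title{Wall-crossing for K-theoretic quasimap invariants at arbitrary level}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We describe GIT wall crossing of genus zero K-theoretic $I$-functions for gauged linear sigma models with any connected reductive gauge group, any representation and any level structure. The quantum difference module is identified with the cohomology of an explicit complex of theta bundles that does not depend on the phase. Every phase filters this complex, and we prove that the result is the Stokes filtration of the difference equation. In a nondegenerate phase the graded pieces are the elliptic cohomology of the GIT quotient and of the topological and mixed vacua of three-dimensional gauge theory. This gives the connection formula between any two phases, with no balancing or positivity assumption, and accounts for all the solutions that the $I$-function misses.
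\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A representation $V$ of a reductive group $G$ has finitely many GIT quotients $\cX_\omega=[V\sslash_\omega G]$. They are the phases of the associated gauged linear sigma model (GLSM). Each phase has an $I$-function that counts genus zero quasimaps~\cite{CKM}, and the wall crossing problem asks how these series are related. In cohomology the model answer is the toric crepant transformation theorem~\cite{CIJ}: the series are analytic continuations of each other, and the connection matrix is a Fourier--Mukai transform. In K-theory the $I$-function solves a $q$-difference equation and depends on a level structure~\cite{RZ}, and connection matrices are made of elliptic functions.

K-theoretic wall crossing has been described for holomorphic symplectic quotients, where it is governed by elliptic stable envelopes~\cite{AO,Ok}. There is also a wall crossing formula for gauged potentials~\cite{GW}. Aleshkin and Liu~\cite{AL} treated $G=\bC^*$. They wrote elliptic central charges as contour integrals, and continued them from one phase to the other by interpolating theta functions. They also observed that two phases usually have different numbers of central charges, even when the wall is crepant. For example, the difference equation of the quintic threefold has order $25$, see~\cite{Wen2}, while its geometric phase provides only $5$ solutions.

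In higher rank there are further difficulties. The $I$-function may converge in some directions and diverge in others. The relevant line bundle on the elliptic cohomology of $[V/G]$ may be indefinite or degenerate, and then there are in general no theta functions to interpolate with.\\

In this paper we solve the problem for every connected reductive $G$, every $V$, every level and all values of the equivariant parameters. Let $H\subset G$ be a maximal torus with cocharacter lattice $\Lambda$ and Weyl group $\sW$, and let $E_H=H/q^\Lambda$. The model determines a piecewise quadratic function $\kappa$ on $\Lambda_\bR$, called the effective level. We compactify $\Lambda_\bR$ to a ball $\oL$, and let $A_\infty$ be the part of the boundary sphere where $\kappa\ge0$. We then consider singular chains on $\oL$ whose coefficient at a point $\lambda$ is an elliptic cohomology class supported on the attracting subspace $V^{\lambda\ge0}$. They form a complex $\cC$ of sheaves on $E_H$. Theorem~\ref{th:comparison} computes the fiber of the quantum difference module at every value $z$ of the K\"ahler variable:
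\[
\Psi_z:\ M(z)\ \xrightarrow{\ \sim\ }\ B(z):=\bH^0\big(E_H,\ \cL_z\otimes\cC(\oL,A_\infty)\big)^{\sW}.
\]
Here $\cL_z$ is a theta bundle twisted by the Poincar\'e bundle. The right hand side is $q$-periodic in $z$. So $\Psi$ is a fundamental solution that is defined on the whole K\"ahler torus and refers to no phase.

A phase $\omega$ filters $\oL$ by the superlevel sets of $h_\omega=\frac12\kappa-\omega$. Theorem~\ref{th:stokes} says that the induced filtration is the Stokes filtration at the corresponding limit point. Thus the Stokes data of all phases, and the connection matrices between them, are induced by inclusions of subsets of one ball. For generic $z$ the cycles adapted to one phase give all of $B(z)$ (Theorem~\ref{th:grr}). This is the general form of the elliptic grade restriction rule of~\cite{AL}.

The critical points of $h_\omega$ are the semiclassical vacua of the three-dimensional gauge theory. The point $\lambda=0$ is the Higgs branch $\cX_\omega$, and the others are topological and mixed vacua. Suppose that they are nondegenerate, as they are for almost all $\omega$ when $G$ is a torus. Then Theorem~\ref{th:decomposition} gives
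\[
\mathrm{gr}_\omega\, M(z)\ \simeq\ \bigoplus_{\lambda\in\Vac_\omega/\sW}\sE_{\omega,\lambda}(z),
\]
where $\sE_{\omega,\lambda}$ is the elliptic cohomology of the vacuum $\lambda$ and has slope $h_\omega(\lambda)$. The missing $20$ solutions for the quintic come from a single topological vacuum.

Theorem~\ref{th:wall} locates the $I$-function in this picture. Every elliptic central charge is the asymptotic expansion of a component of $\Psi$. If $\kappa\le0$ on the effective classes, the series converges to such a component. The behavior of this component in any other phase is read off from the second filtration. In particular, two phases that have only Higgs vacua are related by analytic continuation and an invertible elliptic matrix (Corollary~\ref{cor:ctc}).\\

The module $M(z)$ is the $q$-de Rham cohomology introduced by Aomoto~\cite{Ao}, and finiteness for such modules goes back to~\cite{Ao,Sab}. For the integrands attached to $U_q(\mathfrak{sl}_2)$, Tarasov and Varchenko~\cite{TV} proved that it is dual to a space of theta functions. Grassmannians are studied from this point of view in~\cite{KLY}. The complex $\cC(\oL,A_\infty)$ is modeled on rapid decay homology~\cite{Hi}. In one variable we use the slope filtration of Adams, Birkhoff--Guenther and Sauloy~\cite{Sau}. The description of a one-variable module by a bundle on the elliptic curve with two filtrations is due to Kontsevich and Soibelman, see~\cite{RH}.

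The vacuum equations, and the principle that the Witten index is the sum over all vacua of any phase, come from physics~\cite{IS,GPZ,CK}. So does the expectation that solutions correspond to vacua~\cite{BDP}. The main new step here is Lemma~\ref{lem:key}. It computes the homology of a lattice with coefficients in series of Gaussian growth, for an arbitrary piecewise quadratic exponent. We borrow the use of generating series of cones as cycles from the theory of Shintani cocycles~\cite{So}, and the grading argument of Lemma~\ref{lem:graded} from cellular resolutions~\cite{BS}.

Three limitations should be stated. All results are in genus zero. For nonabelian $G$ we define the $I$-function and the elliptic cohomology of a phase by their abelianization formulas; the first was derived from quasimap spaces in~\cite{Wen1} for free actions. In a degenerate phase the graded pieces are given by a relative chain complex, and we do not reduce it to a closed formula.

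\subsection{Notations}
\begin{enumerate}
\item $0<|q|<1$, $\phi(x)=\prod_{k\ge0}(1-q^kx)$ and $\theta(x)=\phi(x)\phi(q/x)$. Thus
\begin{equation}\label{eq:theta}
\theta(q^kx)=(-x)^{-k}q^{-k(k-1)/2}\,\theta(x).
\end{equation}
\item $s$ is the coordinate on $H$, and $\pi:H\to E_H$ is the projection. The roots of $G$ are denoted by $\alpha$, and $\tW=\Lambda\rtimes\sW$.
\item $\cZ=\mathrm{char}(G)\otimes\bC^*$ is the K\"ahler torus, and $E_G^\vee=\cZ/q^{\mathrm{char}(G)}$. A statement holds for \emph{generic} $z$ if it holds outside a proper closed analytic subset of $E_G^\vee$.
\item The \emph{degree} of the line bundle on $E_H$ with section $\theta(bs^\chi)$ is the quadratic form $\chi^2$ on $\Lambda$. We extend this additively.
\item Chain complexes are graded homologically, and the coefficients are complex.
\item We use Hoffman's bound~\cite{Ho}: the distance to a nonempty polyhedron is at most a constant times the largest violation of its defining inequalities. In particular, a set at bounded distance from two polyhedral cones is at bounded distance from their intersection.
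\end{enumerate}

\section{Geometry of the model}

Let $G$ be connected and reductive. Let $T$ be a torus acting on $V$ and commuting with $G$. We fix an arbitrary point $a\in T$ and write
\[
V=\sum_{i=1}^N U_i,\qquad U_i=a_is^{D_i}.
\]
A superpotential enters the $I$-function of~\cite{AL} only through the R-charges. These multiply the $a_i$ by powers of $q$, so this case is included. A level structure is a class $R=\sum_j m_j\,b_js^{R_j}\in K_{T\times G}(pt)$, where $m_j\in\bZ$ and the $b_j$ are monomials in $a$. We put $\theta(R)=\prod_j\theta(b_js^{R_j})^{m_j}$.

\subsection{Phases and vacua}
The \emph{effective level} is the function on $\Lambda_\bR$ given by
\begin{equation}\label{eq:kappa}
\kappa(\lambda)=\sum_j m_jR_j(\lambda)^2+\sum_{\alpha>0}\alpha(\lambda)^2-\sum_{i:\,D_i(\lambda)>0}D_i(\lambda)^2 .
\end{equation}
It is of class $C^1$, and it is quadratic on each face of the arrangement of hyperplanes $D_i=0$. By a \emph{phase} we mean a nonzero character $\omega$ of $G$. For $\lambda\in\Lambda_\bR$ put
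\[
h_\omega=\tfrac12\kappa-\omega,\qquad \omega_\lambda=-dh_\omega|_\lambda,\qquad J_\lambda=\{i: D_i(\lambda)=0\},\qquad \mathfrak f_\lambda=\bigcap_{i\in J_\lambda}\ker D_i .
\]
Near $\lambda$ the restriction of $\kappa$ to $\mathfrak f_\lambda$ is a quadratic form $\kappa_\lambda$. Let $p_\lambda$ be its number of positive squares.

\begin{definition}
A subset $J\subset J_\lambda$ is an \emph{anticone at $\lambda$} if $\omega_\lambda\in\Cone(D_i:i\in J)$. The point $\lambda$ is a \emph{vacuum} if it has an anticone. The set of vacua is denoted by $\Vac_\omega$.

A vacuum is \emph{nondegenerate} if $\kappa_\lambda$ is nondegenerate and the weights of every anticone at $\lambda$ span $\mathfrak f_\lambda^\perp$. A phase is \emph{nondegenerate} if all its vacua are. It is an \emph{orbifold phase} if the weights of every anticone at $0$ span $\Lambda_\bR^*$.
\end{definition}

Thus $\lambda$ is a vacuum when the fixed subspace $V^\lambda$ has a point that is $H$-semistable for the shifted character $\omega_\lambda$. In an orbifold phase, semistability equals stability for $H$, and hence also for $G$.

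\begin{remark}\label{rem:generic}
A vacuum satisfies the linear equation $\omega|_{\mathfrak f_\lambda}=\kappa_\lambda(\lambda,\cdot)$. So a nondegenerate phase has at most one vacuum on each face, and its vacua are rational.

Let $G$ be a torus. On a face where $\kappa_\lambda$ is degenerate, this equation confines $\omega$ to a proper subspace. On the other faces $\omega\mapsto\omega_\lambda$ is a linear projection onto $\mathfrak f_\lambda^\perp$. Hence every $\omega$ outside finitely many hyperplanes is nondegenerate. Moreover $h_\omega(\lambda)=-\frac12\kappa_\lambda^{-1}(\omega|_{\mathfrak f_\lambda})$ at a vacuum. So outside finitely many quadrics, $h_\omega$ does not vanish at any nonzero vacuum.
\end{remark}

\subsection{Elliptic cohomology of a vacuum}
Let $\vartheta=\theta(R)/\prod_i\theta(U_i^{-1})$. For $z\in\cZ$ we let $\beta\in\Lambda$ act on functions on $H$ by
\begin{equation}\label{eq:action}
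(\beta\cdot F)(s)=z^\beta\,\frac{\vartheta(q^\beta s)}{\vartheta(s)}\,F(q^\beta s).
\end{equation}
The ratio stands for the monomial given by~\eqref{eq:theta}. Together with the usual action of $\sW$ this defines an action of $\tW$.

Put $\Delta=\prod_{\alpha>0}\theta(s^\alpha)$. Elements of $\tW$ multiply $\Delta$ by monomials. The $\Lambda$-invariant holomorphic functions divisible by $\Delta$ are therefore the local sections of a $\sW$-equivariant line bundle $\cL_z$ on $E_H$. Its degree is
\begin{equation}\label{eq:degree}
\sum_iD_i^2-\sum_jm_jR_j^2-\sum_{\alpha>0}\alpha^2 .
\end{equation}
For $\chi\in\mathrm{char}(G)$, multiplication by $s^\chi$ intertwines the actions for $q^\chi z$ and $z$. So the $\cL_z$ form a line bundle on $E_H\times E_G^\vee$.

Let $\cI_\lambda\subset\cO_{E_H}$ be the ideal generated by $\prod_{D_i(\lambda)<0}\theta(U_i)$. It consists of the elliptic classes supported on $V^{\lambda\ge0}$. Consider also the Stanley--Reisner ring
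\[
SR_\lambda=\bC[\theta_i: i\in J_\lambda]\Big/\Big(\prod_{i\in J_\lambda\setminus J}\theta_i\ :\ J\subset J_\lambda\text{ is not an anticone at }\lambda\Big).
\]
The substitution $\theta_i=\theta(U_i)$ turns it into a quotient $\cQ_{\omega,\lambda}$ of $\cO_{E_H}$. For a nondegenerate vacuum we define
\begin{equation}\label{eq:E}
\sE_{\omega,\lambda}(z)=\Big(H^{p_\lambda}\big(E_H,\ \cL_z\otimes\cI_\lambda\otimes\cQ_{\omega,\lambda}\big)\otimes\mathrm{or}_\lambda\Big)^{\sW_\lambda}.
\end{equation}
Here $\mathrm{or}_\lambda$ is the orientation character of a $\sW_\lambda$-invariant maximal positive subspace of $\kappa_\lambda$.

In an orbifold phase we write $\cQ_\omega=\cQ_{\omega,0}$ and $\sE_\omega(z)=H^0(\cL_z\otimes\cQ_\omega)^\sW$. For a torus, $\cQ_\omega$ is the structure sheaf of the fiber of $Ell_T(\cX_\omega)$ over $a$. In general $\sE_\omega$ is the anti-invariant part of the elliptic cohomology of $[V\sslash_\omega H]$. This is the abelianized presentation of the cohomology of $\cX_\omega$, as in~\cite{ES}.

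\begin{Lemma}\label{lem:state}
Let $\lambda$ be a nondegenerate vacuum.
\begin{enumerate}
\item Locally on $E_H$ we have $\mathrm{Tor}_k^{\bC[\theta]}(SR_\lambda,\cO_{E_H})=0$ for $k>0$.
\item The sheaf $\cL_z\otimes\cI_\lambda\otimes\cQ_{\omega,\lambda}$ has cohomology only in degree $p_\lambda$, and the dimension is $|\det\kappa_\lambda|\sum_J\det(D_J)^2$. The sum is over the minimal anticones at $\lambda$. The determinants are taken on the lattices $\Lambda\cap\mathfrak f_\lambda$ and $\Lambda/(\Lambda\cap\mathfrak f_\lambda)$ respectively.
\end{enumerate}
\end{Lemma}

\begin{proof}
Let $d=\dim\mathfrak f_\lambda^\perp$. The complements of the anticones form the simplicial complex dual to the simple polyhedron $\{x\in\bR_{\ge0}^{J_\lambda}:\sum x_iD_i=\omega_\lambda\}$. This complex is a sphere or a ball. By Reisner's theorem~\cite{BH}, $SR_\lambda$ is Cohen--Macaulay of codimension $d$. So it has a multigraded free resolution of length $d$.

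Let $E'\subset E_H$ be the abelian subvariety defined by $\mathfrak f_\lambda$. A point lies in the support of $\cQ_{\omega,\lambda}$ exactly when the indices $i\in J_\lambda$ with $\theta(U_i)=0$ form an anticone. Hence $\cQ_{\omega,\lambda}$ is pulled back from a sheaf of finite length on $E_H/E'$. A free complex of length $d$ over a regular local ring that is exact outside codimension $d$ has no homology in positive degrees (the acyclicity lemma~\cite{BH}). This proves (1).

The length is the Euler characteristic of this resolution on $E_H/E'$, so it does not depend on the $a_i$. For general $a_i$ each minimal anticone $J$ contributes $\det(D_J)^2$ reduced points. Therefore $\cQ_{\omega,\lambda}$ is an iterated extension of $\sum_J\det(D_J)^2$ structure sheaves of translates of $E'$. By~\eqref{eq:kappa} and~\eqref{eq:degree}, the bundle $\cL_z\otimes\cI_\lambda$ has degree $-\kappa_\lambda$ on each translate. By the index theorem and Riemann--Roch~\cite[\S16]{Mu}, its cohomology there lies in degree $p_\lambda$ and has dimension $|\det\kappa_\lambda|$.
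\end{proof}

\subsection{Elliptic chains}
Let $\oL$ be the space of rays in $\{(\lambda,t)\in\Lambda_\bR\oplus\bR:t\ge0\}$. It is a closed ball with interior $\Lambda_\bR$. We write $P_i$ for the locus $D_i\ge0$, and $P_J=\bigcap_{i\in J}P_i$.

For a singular simplex $\sigma$ in $\oL$, let $\cI_\sigma\subset\cO_{E_H}$ be the ideal generated by $\prod_{i:\,\sigma\not\subset P_i}\theta(U_i)$. Passing to a face of $\sigma$ enlarges this ideal. So for $A'\subset A\subset\oL$ the usual boundary operator defines complexes of sheaves
\[
\cC_k(A)=\bigoplus_{\sigma\subset A,\ \dim\sigma=k}\cI_\sigma,\qquad \cC(A,A')=\cC(A)/\cC(A').
\]

\begin{Lemma}\label{lem:graded}
Locally on $E_H$, the complex $\cC(A,A')$ is obtained by base change from a complex of free $\bZ^N$-graded $\bC[\theta_1,\dots,\theta_N]$-modules. The part of this complex of multidegree $n\in\bZ_{\ge0}^N$ is the singular chain complex of $(A\cap P_J,A'\cap P_J)$, where $J=\{i:n_i=0\}$. Consequently:
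\begin{enumerate}
\item An inclusion of pairs that is a homology isomorphism inside every $P_J$ induces a quasi-isomorphism on $\cC$.
\item For a semialgebraic pair, $\cC(A,A')$ is a perfect complex.
\end{enumerate}
\end{Lemma}

\begin{proof}
Replace $\theta(U_i)$ by a variable $\theta_i$ in the definition. The monomial $\theta^n$ belongs to the ideal of $\sigma$ exactly when $\sigma\subset P_J$. Part (1) follows because quasi-isomorphisms of non-negatively graded free complexes survive base change. In (2) the homology is bounded and is generated by its finite-dimensional squarefree parts.
\end{proof}

\begin{definition}
Let $A_\infty\subset\partial\oL$ be the set of directions with $\kappa\ge0$. For a phase $\omega$ and $c\in\bQ$, let $A_c=\{h_\omega\ge c\}\cup A_\infty$. The spaces of \emph{elliptic cycles} are
\[
B_k(z)=\bH^{-k}\big(E_H,\cL_z\otimes\cC(\oL,A_\infty)\big)^\sW,\qquad
B_k^{\omega,c}(z)=\bH^{-k}\big(E_H,\cL_z\otimes\cC(A_c,A_\infty)\big)^\sW .
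\]
Here and below we omit the subscript $k$ when it is $0$. An \emph{elliptic brane} on $[V/G]$ is a linear functional on $B(z)$.
\end{definition}

The set $A_c$ is compact and semialgebraic. Indeed, it is the set of rays on which the function
\begin{equation}\label{eq:kc}
\kappa_c(\lambda,t)=\kappa(\lambda)-2t\,\omega(\lambda)-2ct^2
\end{equation}
is non-negative. So the spaces of elliptic cycles are finite-dimensional.

By Hardt's theorem~\cite{BCR}, the restriction of $h_\omega$ to each $P_J$ is a trivial fibration near $-\infty$. Hence $P_J\cap\{c\le h_\omega<c'\}$ has no Borel--Moore homology for $c<c'\ll0$. By Lemma~\ref{lem:graded}, $\cC(A_c,A_\infty)$ stabilizes as $c\to-\infty$. We denote the stable spaces by $B_k^\omega(z)$. The inclusion $A_c\subset\oL$ induces
\[
\iota_\omega:\ B_k^\omega(z)\to B_k(z).
\]

\section{Higgs branch and the quantum difference module}

\subsection{Quantum difference module}
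Put
\[
\Phi=\prod_\alpha\phi(s^\alpha)\prod_i\phi(qU_i),\qquad\text{so that}\qquad \vartheta\,\Phi=\theta(R)\,\frac{\prod_\alpha\phi(s^\alpha)}{\prod_i\phi(U_i^{-1})}.
\]
The last expression is the integrand of the solid torus partition function. We close it under descendant insertions and $q$-shifts of all the variables:
\[
\bF=\bigcup_{n\ge1}\bC[H]\,\Phi_n,\qquad \Phi_n=\Delta\prod_i\phi(q^nU_i).
\]
This is an increasing union. It contains $\Phi$ and is stable under the action of $\tW$.

\begin{definition}
Let $M_k(z)=H_k(\tW,\bF)$, for the action~\eqref{eq:action}. The \emph{quantum difference module} is the family of coinvariants $M(z)$, together with the isomorphisms $s^\chi:M(q^\chi z)\to M(z)$ for $\chi\in\mathrm{char}(G)$.
\end{definition}

A solution on the lattice $q^{\mathrm{char}(G)}z$ is a linear functional $\xi$ on $M(z)$. Its value at $q^\chi z$ with insertion $F$ is $\xi(s^\chi F)$. For $G=\bC^*$ and $R=\sum_{D_i>0}U_i^{-1}$, formula~\eqref{eq:action} gives the relation
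\[
\Big[\prod_{D_i>0}(q^{1-D_i}U_i;q)_{D_i}-z\prod_{D_i<0}(U_i^{-1};q)_{-D_i}\Big]\Phi=0\quad\text{in }M(z).
\]
Since $s$ acts on solutions as the shift $z\mapsto qz$, this is the equation of~\cite[\S4.1]{AL}.

\begin{remark}
If $G$ is a torus and the $a_i$ are general, the module is generated by $\Phi$. Indeed, at any $s\in H$ the weights with $U_i(s)\in q^\bZ$ are linearly independent. So some $\beta\cdot\Phi$ does not vanish at $s$, and the Nullstellensatz gives $\bF=\sum_\beta\bC[H]\,(\beta\cdot\Phi)$.
\end{remark}

\subsection{$I$-function and central charges}\label{sec:I}
Let $\omega$ be an orbifold phase. Let $\Eff_\omega\subset\Lambda_\bR$ be the union of the cones $P_J$ over the anticones $J$ at $0$. For each such $J$, the character $\omega$ is a positive combination of a spanning subset of the weights $D_i$, $i\in J$. Hence there is $\epsilon>0$ with
\begin{equation}\label{eq:eff}
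\omega(\lambda)\ge\epsilon|\lambda|\qquad\text{for }\lambda\in\Eff_\omega .
\end{equation}
For $F\in\bF^\sW$ we define
\begin{equation}\label{eq:I}
I_\omega(F)=\sum_{\beta\in\Lambda}(\beta\cdot F)\big|_{\cQ_\omega}.
\end{equation}
This means the following. For each of the finitely many points of the support of $\cQ_\omega$ we choose a lift to $H$. The germ of $\beta\cdot F$ at this lift defines a germ of a section of $\cL_z$, and we take its image in $\cL_z\otimes\cQ_\omega$. Changing the lift only reindexes the sum.

The germ of $(\beta\cdot F)/\Delta$ is divisible by the product of the $\theta(U_i)$ with $D_i(\beta)\ll0$. So only those $\beta$ at bounded distance from $\Eff_\omega$ contribute. Thus~\eqref{eq:I} is a formal series in $z$ with values in $\sE_\omega$. We extend $I_\omega$ to $\bF$ by averaging over $\sW$. It is then $\tW$-invariant, so it is a formal solution of the quantum difference module.

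We have
\[
\frac{\beta\cdot\Phi}{\Phi}=z^\beta\,\frac{\theta(R)(q^\beta s)}{\theta(R)(s)}\prod_\alpha\frac{\phi(q^{\alpha(\beta)}s^\alpha)}{\phi(s^\alpha)}\prod_i\frac{\phi(U_i^{-1})}{\phi(q^{-D_i(\beta)}U_i^{-1})}.
\]
Up to the conventions for $q^{\pm1}$ and for the normalization of $z$, these are the coefficients of the level $R$ quasimap $I$-function~\cite{RZ,Wen1,AL}. So $I_\omega(\Phi)$ is the $I$-function multiplied by the K-theoretic Gamma class, and $I_\omega(f\Phi)$ has the descendant insertion $f\in K_G(pt)$. Fractional degrees and twisted sectors come from points of the support that differ by fractional powers of $q$.

The \emph{elliptic central charge} of a brane $\cE\in\sE_\omega(z)^*$ is $\langle\cE,I_\omega(F)\rangle$. For $G=\bC^*$, a theta function defines such a functional through the residue pairing, and this gives the sum of residues in the proof of~\cite[Theorem 4.3]{AL}.

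\subsection{Slopes}\label{sec:slopes}
Fix $z$ and any phase $\omega$. We restrict the module to the curve $u\mapsto u^\omega z$, which tends to the limit point of the phase as $u\to0$. The result is
\[
\bM_k=H_k\big(\tW,\bF\otimes\bC(u)\big),\qquad (\sT F)(u)=s^\omega F(qu).
\]
Let $\cA^c$ be the space of germs at $t=+\infty$ of sequences that satisfy $|f_t|\le|q|^{ct^2}C^t$ for some $C$. Let $\cA=\bigcup_c\cA^c$. Through $u=q^t$ these spaces are modules over $\bC(u)$, and over convergent Puiseux series in $u$ once roots of $q$ are chosen. The spaces of \emph{flat germs}
\[
\Flat_k^c=\big(\bM_k\otimes_{\bC(u)}\cA^c\big)^{\sT}
\]
form the \emph{Stokes filtration} of $\Flat_k=\bigcup_c\Flat^c_k$. If $(F_t)$ represents a flat germ, the class $[s^{t\omega}F_t]\in M_k(z)$ does not depend on $t\gg0$. This defines $\ev:\Flat_k\to M_k(z)$.

We use the following theorem~\cite{Sau}. Over convergent Puiseux series, a finite-dimensional $q$-difference module has a basis $e_j$ in which $\sT$ is triangular, with diagonal entries $\gamma_ju^{-2c_j}$ where $\gamma_j\in\bC^*$ and $c_j\in\bQ$. We call the numbers $c_j$ the \emph{slopes}.

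\begin{Lemma}\label{lem:slopes}
Let $\bM$ be a finite-dimensional $q$-difference module. Then $\sT-1$ is surjective on $\bM\otimes\cA^c$, and its kernel has dimension $\#\{j:c_j\ge c\}$. A basis of flat germs is an $\cA$-basis of $\bM\otimes\cA$.
\end{Lemma}

\begin{proof}
By the snake lemma we may assume that the rank is one. Then $\gamma^{-t}q^{c_1t(t-1)}e_1$ is a flat germ. Dividing by it, we reduce to the operator $f_t\mapsto f_{t+1}-f_t$ on $\cA^{c-c_1}$. If $c>c_1$, it is inverted by summing from infinity. Otherwise its kernel consists of the constants, and summing from a finite point shows that it is surjective.
\end{proof}

\section{Elliptic cycles and solutions}

\subsection{Series supported on cones}
In this subsection $L$ is any lattice and the $D_i$ are nonzero integral linear forms on it. The function $\kappa$ on $L_\bR$ is continuous, and is a rational quadratic form on each cone of a complete rational fan. The ring $\cO$ is the local ring of a complex manifold at a point, and the $\theta_i\in\cO$ are nonzero. In the applications we omit the indices with $D_i=0$, which never occur in the ideals $\cI_\sigma$.

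Let $P\subset L_\bR$ be a nonempty finite union of rational polyhedral cones, and let $J$ be a set of indices. We compare three complexes.

\emph{Series.} Let $\cS_J(P)$ be the $\bC[L]$-module of formal series $\sum_{\beta\in L}b_\beta y^\beta$ with the following property. For some $n$ we have $b_\beta=0$ whenever $\dist(\beta,P)>n$, and
\begin{equation}\label{eq:growth}
b_\beta=g_\beta\prod_{i\in J,\ D_i(\beta)<-n}\theta_i,\qquad \sup|g_\beta|\le|q|^{-\kappa(\beta)/2-n(1+|\beta|)},
\end{equation}
where the $g_\beta$ are holomorphic on a common neighborhood of the point. Let $\Br$ be the normalized bar resolution of $\bC$ over $\bC[L]$. The shuffle product makes it a commutative dg algebra, functorial in $L$. It has elements $e_v$ of degree one with $de_v=1-y^v$. The complex $\cS_J(P)\otimes_{\bC[L]}\Br$ computes $H_*(L,\cS_J(P))$.

\emph{Singular chains.} Let $\widetilde\cC_J(P)$ be the augmented singular chain complex of the set of rays in $P\cap\{\kappa\ge0\}$. A simplex $\sigma$ with $k\ge0$ vertices is placed in degree $k$. Its coefficient lies in the ideal generated by $\prod_{i\in J,\ \sigma\not\subset P_i}\theta_i$.

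\emph{Lattice chains.} Let $\cT_J(P)$ be defined in the same way, with the following simplices. A simplex is a tuple $(v_1,\dots,v_k)$ of lattice vectors that lie in an open half-space and span a cone contained in $P\cap\{\kappa\ge0\}$.

There is an obvious chain map $\cT_J(P)\to\widetilde\cC_J(P)$. There is also a map
\begin{equation}\label{eq:shintani}
\cT_J(P)\to\cS_J(P)\otimes_{\bC[L]}\Br,\qquad b\,(v_1,\dots,v_k)\ \mapsto\ \frac{b}{\prod_j(1-y^{v_j})}\otimes e_{v_1}\cdots e_{v_k}.
\end{equation}
The fraction is expanded in non-negative powers of the $y^{v_j}$. Its coefficients grow polynomially and $\kappa\ge0$ on its support, so~\eqref{eq:growth} holds. The Leibniz rule shows that~\eqref{eq:shintani} is a chain map.

\begin{Lemma}\label{lem:key}
Both maps are quasi-isomorphisms.
\end{Lemma}

\begin{proof}
\emph{Step 1: removing the theta functions.} Let $X$ be one of $\cS$, $\widetilde\cC$, $\cT$, and let $i\notin J$. There is an exact sequence
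\[
0\to X_J(P\cap P_i)\to X_J(P\cap P_i)\oplus X_J(P)\to X_{J\cup\{i\}}(P)\to0
\]
with maps $g\mapsto(\theta_ig,-g)$ and $(g',g'')\mapsto g'+\theta_ig''$. For $\cS$, surjectivity follows by splitting a series according to whether $D_i(\beta)\ge-n$ and using Hoffman's bound. By the five lemma we may assume $J=\emptyset$, and we drop it from the notation.

\emph{Step 2: Mayer--Vietoris.} Let $P=P'\cup P''$. In all three cases $X(P')\cap X(P'')=X(P'\cap P'')$. We claim that $X(P')+X(P'')\to X(P)$ is a quasi-isomorphism. For $\cS$ it is an equality. For $\widetilde\cC$ it holds because compact semialgebraic sets can be triangulated.

For $\cT$, consider pointed rational cones $\sigma_1,\dots,\sigma_m\subset\{\kappa\ge0\}$. The complex $\cT(\sigma_j)$ is the augmented complex of a full simplex, and $\cT(\sigma_j)\cap\cT(\sigma_l)=\cT(\sigma_j\cap\sigma_l)$. By induction on $m$, the map $\sum_j\cT(\sigma_j)\to\widetilde\cC(\bigcup_j\sigma_j)$ is a quasi-isomorphism. Passing to the limit gives
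\begin{equation}\label{eq:limit}
H_*(\cT(P))=\varinjlim\nolimits_A\, H_*(\widetilde\cC(A)),
\end{equation}
where $A$ runs over the finite unions of rational cones in $P\cap\{\kappa\ge0\}$. Every such $A$ is a union of pointed cones each of which lies in $P'$ or in $P''$. So $\cT(P')+\cT(P'')$ has the same homology.

\emph{Step 3: collapsing a cone.} Let $\sigma=\{\ell_j\ge0\text{ for all }j\}$ be a pointed rational cone on which $\kappa$ agrees with a quadratic form $Q$. Let $v$ be a lattice vector in the span of $\sigma$ such that $-v\notin\sigma$ and $\partial_vQ\ge0$ on $\sigma$. Put
\[
\partial_v\sigma=\bigcup_{\ell_j(v)<0}\sigma\cap\{\ell_j=0\}.
\]
This set has smaller dimension than $\sigma$. It is empty if $v\in\sigma$, and we put $\cS(\emptyset)=0$. We claim that $1-y^v$ is bijective on $\cS(\sigma)/\cS(\partial_v\sigma)$.

Every $b\in\cS(\sigma)$ is supported in some $\sigma_n=\{\ell_j\ge-n\text{ for all }j\}$. Define
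\[
(\mathsf Gb)_\beta=\sum_{k\ge0}b_{\beta-kv}\quad\text{for }\beta\in\sigma_n,\qquad (\mathsf Gb)_\beta=0\quad\text{otherwise}.
\]
Some $\ell_j(v)$ is positive, so only the terms with $k=O(1+|\beta|)$ occur. On $\sigma_n$ we have $\kappa=Q+O(1+|\beta|)$, and the linear function $\partial_vQ$ is bounded below. Hence $\kappa(\beta-kv)\le\kappa(\beta)+O(1+|\beta|)$ in each term, and $\mathsf Gb\in\cS(\sigma)$.

The series $(1-y^v)\mathsf Gb-b$ is supported in $(\sigma_n+v)\setminus\sigma_n$, which is at bounded distance from $\partial_v\sigma$. This proves surjectivity. Next, $\mathsf G$ preserves $\cS(\partial_v\sigma)$, because adding $v$ decreases every $\ell_j$ with $\ell_j(v)<0$. Since $\mathsf G(1-y^v)b=b$ for large $n$, injectivity follows.

The element $y^v$ acts trivially on $H_*(L,-)$. Therefore $\cS(\partial_v\sigma)\subset\cS(\sigma)$ induces an isomorphism on this homology.

Suppose in addition that $v\notin\sigma$. Then $\partial_v\sigma\subset\sigma$ also induces quasi-isomorphisms on $\widetilde\cC$ and $\cT$. Indeed, moving in the direction $v$ until one reaches $\partial_v\sigma$ is a deformation retraction of $\sigma\setminus0$ that preserves $\{\kappa\ge0\}$. It also preserves the sets $(A+\bR_{\ge0}v)\cap\sigma$, which are cofinal in~\eqref{eq:limit}.

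\emph{Step 4: induction on $\dim P$.} For $P=\{0\}$ we have $\cS(P)=\cO[L]$, and all three complexes compute $\cO$ in degree $0$. By Step 2 it is enough to treat one pointed cone $\sigma$ on which $\kappa=Q$.

Let $\dim\sigma\ge2$. Choose a lattice vector $v$ in the span of $\sigma$ with $\pm v\notin\sigma$. The function $\partial_vQ$ is linear and rational. If it changes sign on $\sigma$, we cut $\sigma$ along its kernel and use Step 2. On each piece Step 3 applies to $v$ or to $-v$, and it lowers the dimension.

Finally let $\sigma=\bR_{\ge0}v$. If $\kappa(v)\ge0$, all three complexes are acyclic; for the series this is Step 3. If $\kappa(v)<0$, the two complexes of chains are those of $\{0\}$. The coefficients of the series now have Gaussian decay, so $b_\beta\mapsto-\sum_{k\ge1}b_{\beta+kv}$, for $\beta\in\sigma_n$, inverts $1-y^v$ on $\cS(\sigma)/\cS(\{0\})$. This reduces us to $P=\{0\}$.
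\end{proof}

\subsection{The global fundamental solution}

\begin{Theorem}[Comparison]\label{th:comparison}
For all $G$, $V$, $R$, $a$, $z$ and $k$ there is a natural isomorphism
\[
\Psi_z:\ M_k(z)\xrightarrow{\ \sim\ }B_k(z).
\]
It commutes with the shifts $s^\chi$. For $F\in\bF$, the class $\Psi_z(F)\in B(z)$ depends holomorphically on $z\in\cZ$. In particular, the solutions of the quantum difference module are exactly the elliptic branes on $[V/G]$.
\end{Theorem}

Holomorphic dependence means that $\Psi_z(F)$ comes from a section of the coherent direct image sheaf on $\cZ$.

\begin{proof}
Let $\cO^{mod}\subset\pi_*\cO_H$ be the sheaf of functions that have polynomial growth on $H$, locally uniformly over $E_H$. Put $\cN=\bigcup_n\Phi_n\cO^{mod}$. Cohomology on the compact space $E_H$ commutes with filtered colimits. So Lemma~\ref{lem:gaga} gives $R\Gamma(E_H,\cN)=\bF$, and therefore
\begin{equation}\label{eq:dR}
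M_k(z)=\bH^{-k}\big(E_H,\ \cN\otimes_{\bC[\Lambda]}\Br\big)^\sW .
\end{equation}

We compute the stalks of $\cN$. Choose a lift to $H$ of a point of $E_H$. A germ $F$ of $\cN$ is determined by the series $\sum_\beta\Delta^{-1}(\beta\cdot F)\,y^\beta$, whose coefficients are germs at this lift. Near the lift, the function $\phi(q^kU_i)$ tends to $1$ as $k\to+\infty$. It divides $\theta(U_i)$ for every $k$. For $k\ll0$ we have
\[
\phi(q^kU_i)=\frac{(-U_i)^{-k}q^{-k(k-1)/2}}{\phi(q^{1-k}U_i^{-1})}\,\theta(U_i),
\]
which is $\theta(U_i)$ times a unit of size $|q|^{-k^2/2+O(k)}$. The monomial $\Delta^{-1}(\beta\cdot\Delta)$ has size $|q|^{d(\beta)/2+O(|\beta|)}$, where $d$ is the form~\eqref{eq:degree}. Since $\kappa(\beta)=-d(\beta)+\sum_{D_i(\beta)<0}D_i(\beta)^2$, the stalk of $\cN$ is exactly $\cS_J(\Lambda_\bR)$. Here $J$ is the set of all indices and $\theta_i=\theta(U_i)$.

The map~\eqref{eq:shintani} depends on the lift, so we globalize it as follows. Let $\cP=\pi_!\bC$. This is a local system of free rank one $\bC[\Lambda]$-modules, and $\cL_z\otimes\cP\subset\cN$ consists of the functions supported on finitely many sheets. Let $\cT$ and $\widetilde\cC$ be the complexes of sheaves with stalks $\cT_J(\Lambda_\bR)$ and $\widetilde\cC_J(\Lambda_\bR)$. We have maps
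\begin{equation}\label{eq:zigzag}
\cN\otimes_{\bC[\Lambda]}\Br\ \longleftarrow\ \cL_z\otimes\cT\otimes\big(\cP\otimes_{\bC[\Lambda]}\Br\big)\ \longrightarrow\ \cL_z\otimes\widetilde\cC .
\end{equation}
The left map is the $\Br$-linear extension of~\eqref{eq:shintani}, with the lift supplied by $\cP$. The right map uses the augmentation $\cP\otimes_{\bC[\Lambda]}\Br\to\bC$, which is a quasi-isomorphism. Both maps involve no choices, so they are $\sW$-equivariant and commute with $s^\chi$. Both are quasi-isomorphisms by Lemma~\ref{lem:key}.

The complex $\widetilde\cC$ is the cone of the augmentation $\cC(A_\infty)\to\cO_{E_H}$. Every $P_J\subset\oL$ is contractible, so $\cC(\oL)\to\cO_{E_H}$ is a quasi-isomorphism by Lemma~\ref{lem:graded}. Hence $\widetilde\cC\simeq\cC(\oL,A_\infty)$, and~\eqref{eq:dR} gives $\Psi_z$.

Lemma~\ref{lem:key} allows germs in the variables $(s,z)$. So~\eqref{eq:zigzag} is also a diagram of quasi-isomorphisms over $E_H\times\cZ$, and this gives the holomorphic dependence.
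\end{proof}

\subsection{The Stokes filtration of a phase}

\begin{Theorem}[Stokes filtration]\label{th:stokes}
For every phase $\omega$ and all $z$ and $k$, the module $\bM_k$ is finite-dimensional. For $c\in\bQ$ there are natural isomorphisms
\[
\Flat_k^c\ \simeq\ B_k^{\omega,c}(z).
\]
They are compatible with changing $c$, and they identify $\Psi_z\circ\ev$ with $\iota_\omega$. In particular, the maps $B_k^{\omega,c'}(z)\to B_k^{\omega,c}(z)$ are injective for $c<c'$, and the quotient is $\bH^{-k}(\cL_z\otimes\cC(A_c,A_{c'}))^\sW$.
\end{Theorem}

\begin{proof}
The bar complex of $\tW$ with coefficients in $\bF\otimes\bC[u^{\pm1}]$ is free of countable rank over $\bC[u^{\pm1}]$. Together with $\sT$ it is therefore defined over $\mathbf k[u^{\pm1}]$, for a countable field $\mathbf k\subset\bC$ that contains $q$. Let $u_0$ be transcendental over $\mathbf k$. Then $u\mapsto q^tu_0$ is an embedding of fields $\mathbf k(u)\to\bC$ for every $t$. Hence
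\begin{equation}\label{eq:basis}
\text{a basis of }\bM_k\text{ defined over }\mathbf k(u)\text{ specializes to a basis of each }M_k(q^{t\omega}u_0^\omega z).
\end{equation}
By Theorem~\ref{th:comparison}, $\bM_k$ is finite-dimensional.

Let $\bZ$ act on $\bF\otimes\cA^c$ through $\sT$. Since $\cA^c$ is a vector space over $\bC(u)$, we have $H_k(\tW,\bF\otimes\cA^c)=\bM_k\otimes_{\bC(u)}\cA^c$. By Lemma~\ref{lem:slopes} this space has no $\bZ$-coinvariants. The Hochschild--Serre sequence gives
\begin{equation}\label{eq:HS}
\Flat_k^c=H_{k+1}\big(\tW\times\bZ,\ \bF\otimes\cA^c\big).
\end{equation}

Let $\widetilde\cA^c$ be the space of sequences on $\bZ$ that vanish for $t\ll0$ and whose germ lies in $\cA^c$. There is an exact sequence
\begin{equation}\label{eq:germs}
0\to\bF\otimes\bC[\bZ]\to\bF\otimes\widetilde\cA^c\to\bF\otimes\cA^c\to0 .
\end{equation}
The spaces $\bC[\bZ]$ and $\widetilde\cA^c$ are increasing unions of weighted $\ell^\infty$ spaces. By Lemma~\ref{lem:gaga}, the first two terms of~\eqref{eq:germs} are the derived global sections of the corresponding vector valued versions of $\cN$.

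Put $L=\Lambda\oplus\bZ$, and encode a germ $(F_t)$ of one of these sheaves by the series
\[
\sum_{\beta,t}\Delta^{-1}\,\beta\cdot(s^{t\omega}F_t)\ y^{(\beta,t)}.
\]
Compared with the previous proof, the size of the coefficients acquires the factor $|q|^{t\omega(\beta)+ct^2+O(t)}$. So the two stalks are $\cS_J(\{t=0\})$ and $\cS_J(\{t\ge0\})$, for the function $\kappa_c$ of~\eqref{eq:kc}. The corresponding sets of rays are $A_\infty$ and $A_c$.

We now form~\eqref{eq:zigzag} for the lattice $L$ and these two sets, with $\cP$ replaced by $\cP\otimes\bC[\bZ]$, and we pass to the quotient. Lemma~\ref{lem:key} identifies~\eqref{eq:HS} with $B_k^{\omega,c}(z)$. The degrees agree because a $k$-simplex has $k+1$ vertices. The construction is compatible with changing $c$.

The connecting homomorphism of~\eqref{eq:germs} takes values in $H_k(\tW\times\bZ,\bF\otimes\bC[\bZ])=M_k(z)$. It sends a flat germ to the telescoping sum $\sum_t\big([s^{t\omega}F_t]-[s^{(t-1)\omega}F_{t-1}]\big)$, so it equals $\ev$. On the other side it is the connecting morphism $\cC(A_c,A_\infty)\to\widetilde\cC$, which is the inclusion into $\cC(\oL,A_\infty)\simeq\widetilde\cC$. Since~\eqref{eq:zigzag} is functorial for $\Lambda\subset L$, we get $\Psi_z\circ\ev=\iota_\omega$. This holds up to a universal sign, which we absorb into $\Psi_z$.
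\end{proof}

\begin{Theorem}[Elliptic grade restriction rule]\label{th:grr}
For every phase $\omega$ and generic $z$, the maps $\iota_\omega:B_k^\omega(z)\to B_k(z)$ are isomorphisms. The connection matrix between the flat germs of two phases $\omega_\pm$ is $\iota_{\omega_-}^{-1}\iota_{\omega_+}$.
\end{Theorem}

\begin{proof}
Take the point $u_0^\omega z$ of~\eqref{eq:basis} as the base point. There a flat germ is determined by its value. So $\ev$ is injective, and it is bijective by Lemma~\ref{lem:slopes}. By Theorem~\ref{th:stokes}, $\iota_\omega$ is an isomorphism at this point for all $k$.

The maps $\iota_\omega$ come from a morphism of perfect complexes on $E_G^\vee$. The support of its cone is a closed analytic subset, and we have just found a point outside it. Finally, the connection matrix is by definition the composite of $\ev$ for $\omega_+$ with the inverse of $\ev$ for $\omega_-$.
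\end{proof}

\subsection{Decomposition by vacua}

\begin{Theorem}[Decomposition]\label{th:decomposition}
Let $\omega$ be a nondegenerate phase and let $z$ be arbitrary. Then $\bM_k=0$ for $k>0$. The graded piece of slope $c$ of the Stokes filtration of $\bM$ is
\[
\mathrm{gr}^c\,\Flat\ \simeq\ \bigoplus_{\lambda\in\Vac_\omega/\sW,\ \ h_\omega(\lambda)=c}\sE_{\omega,\lambda}(z).
\]
In particular, the rank of the quantum difference module is $\sum_{\lambda\in\Vac_\omega/\sW}\dim\sE_{\omega,\lambda}$ in every nondegenerate phase. For a torus it equals
\[
\sum_{\lambda\in\Vac_\omega}|\det\kappa_\lambda|\sum_J\det(D_J)^2,
\]
where $J$ runs over the minimal anticones at $\lambda$.
\end{Theorem}

\begin{proof}
Write $h=h_\omega$. Choose $c'>c$ such that no vacuum has $c<h<c'$. Lemmas~\ref{lem:deform} and~\ref{lem:graded} and excision give
\[
\cC(A_c,A_{c'})\simeq\bigoplus_{\lambda\in\Vac_\omega,\ h(\lambda)=c}\cC(Y_\lambda,Y_\lambda\setminus\lambda),
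\]
where $Y_\lambda$ is a small neighborhood of $\lambda$ in $\{h\ge c\}$. We compute one summand.

Near $\lambda$ we have $\kappa=Q-\sum_{i\in J_\lambda}\max(D_i,0)^2$ for a quadratic form $Q$. Its restriction to $\mathfrak f_\lambda$ is the nondegenerate form $\kappa_\lambda$. So there is a $\sW_\lambda$-invariant $Q$-orthogonal splitting $\Lambda_\bR=\mathfrak f_+\oplus\mathfrak f_-\oplus\mathfrak n$, with $\mathfrak f_\lambda=\mathfrak f_+\oplus\mathfrak f_-$, in which
\[
h(\lambda+x_++x_-+w)=c+|x_+|^2-|x_-|^2-\omega_\lambda(w)+\kappa'(w).
\]
Here $\kappa'$ is continuous and homogeneous of degree $2$, and $\dim\mathfrak f_+=p_\lambda$.

The indices outside $J_\lambda$ contribute the constant factor $\cI_\lambda$ to the coefficients. By Lemma~\ref{lem:graded} it remains to find the homology of $(Y_\lambda\cap P_J,\ Y_\lambda\cap P_J\setminus\lambda)$ for each $J\subset J_\lambda$.

Suppose that $J$ is not an anticone at $\lambda$. By Farkas' lemma there is $v\in P_J$ with $\omega_\lambda(v)<0$. Then $h$ strictly increases along $v$ near $\lambda$. Translation along $v$, cut off away from $\lambda$, is a homotopy of the pair that moves $Y_\lambda\cap P_J$ off the point $\lambda$. So the homology vanishes.

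Suppose that $J$ is an anticone. By nondegeneracy, $\omega_\lambda(w)\ge\epsilon|w|$ on $\mathfrak n\cap P_J$. So for small $w\neq 0$ in this cone, $-\omega_\lambda(\tau w)+\kappa'(\tau w)$ is strictly decreasing in $\tau\in[0,1]$. Scaling $x_-$ and $w$ to zero retracts the pair onto a disk in $\lambda+\mathfrak f_+$ relative to the punctured disk. So the homology is $\mathrm{or}_\lambda$ in degree $p_\lambda$.

Thus over $\bC[\theta]$ the homology lies in degree $p_\lambda$, is generated by the class of the disk, and is isomorphic to $SR_\lambda\otimes\mathrm{or}_\lambda$. By Lemma~\ref{lem:state}(1),
\begin{equation}\label{eq:local}
\cC(Y_\lambda,Y_\lambda\setminus\lambda)\simeq\cI_\lambda\otimes\cQ_{\omega,\lambda}\otimes\mathrm{or}_\lambda\,[p_\lambda].
\end{equation}
By Lemma~\ref{lem:state}(2), after tensoring with $\cL_z$ this complex has hypercohomology only in degree $0$. Now take $\sW$-invariants and apply Theorem~\ref{th:stokes}, noting that $\Flat^c_k=0$ for $c\gg0$. The statement about the rank follows from Theorems~\ref{th:comparison} and~\ref{th:grr}.
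\end{proof}

\section{Wall crossing}

Let $\omega$ be an orbifold phase. By~\eqref{eq:eff}, the origin is an isolated point of $A_0\cap\Eff_\omega$. A simplex whose coefficient has nonzero image in $\cQ_\omega$ lies in $P_J$ for an anticone $J$ at $0$. So taking the coefficient of the point $0$ in a $0$-chain is a chain map $\cC(A_0,A_\infty)\to\cQ_\omega$. It induces the \emph{restriction to the Higgs branch}
\[
\rho_\omega:\ B^{\omega,0}(z)\to\sE_\omega(z).
\]
This map vanishes on $B^{\omega,c}$ for $c>0$. In a nondegenerate phase it is the projection onto the summand $\lambda=0$ of Theorem~\ref{th:decomposition}, by~\eqref{eq:local}.

We call $\omega$ \emph{convergent} if $\kappa\le0$ on $\Eff_\omega$. Then~\eqref{eq:growth} and~\eqref{eq:eff} show that $I_\omega(F)$ converges absolutely near $q^{t\omega}z$ for every $z$ and all $t\gg0$. Also $\{h_\omega\ge c\}\cap\Eff_\omega$ is compact for every $c$, and it contains no point other than $0$ when $c=0$. So $\rho_\omega$ extends to all of $B^\omega(z)$ by adding up the coefficients of all points of $\Lambda_\bR$.

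To treat divergent series, let $\widehat\cA$ be the Hausdorff completion of $\cA^0$ for the seminorm $\|f\|=\limsup|f_t|^{1/t}$. The term of degree $\beta$ of the series $I_\omega(s^{t\omega}F)$ has seminorm $O(|q|^{\omega(\beta)})$. So this series, which is $I_\omega(F)$ at the point $q^{t\omega}z$, converges in $\sE_\omega(z)\otimes\widehat\cA$. A sequence equals its sum in this completion exactly when the series is the asymptotic expansion of the sequence as $t\to\infty$. We obtain an $\cA^0$-linear map
\[
I_\omega:\ \bM\otimes\cA^0\to\sE_\omega(z)\otimes\widehat\cA,\qquad (F_t)\mapsto I_\omega(s^{t\omega}F_t),
\]
which takes $\sT$ to the shift of $t$. In a convergent phase the same formula is defined on $\bM\otimes\cA$ and takes values in germs of sequences.

\begin{Lemma}\label{lem:higgs}
For $m\in\Flat^0=B^{\omega,0}(z)$, the element $I_\omega(m)$ is the constant sequence $\rho_\omega(m)$. If $\omega$ is convergent, this holds for all $m\in\Flat$ as an equality of germs.
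\end{Lemma}

\begin{proof}
We use the proof of Theorem~\ref{th:stokes} with $c=0$. The map $I_\omega$ is defined on stalks: one projects the coefficients of $\sum b_{\beta,t}y^{(\beta,t)}$ to $\cQ_\omega$ and sums over $\beta$. This operation is equivariant for the projection $L\to\bZ$. The homology of $\bZ$ is computed by the two-term complex with generator $e_1$ in degree one, and a flat germ is the coefficient of $e_1$. Hence both sides of the lemma are induced by morphisms
\[
\cL_z\otimes\cC(A_0,A_\infty)\to\cL_z\otimes\cQ_\omega\otimes\widehat\cA
\]
in the derived category of sheaves. The source lives in non-negative degrees and the target in degree $0$. So it is enough to compare the two morphisms on the homology sheaf of degree $0$.

This sheaf is generated by the lattice chains $b\,(v)$ with $v=(\beta,k)$ and $k>0$. Such a chain represents the point $\beta/k$, and~\eqref{eq:shintani} sends it to $b(1-y^v)^{-1}\otimes e_v$. The projection to $\bZ$ sends $e_v$ to $(1+y+\dots+y^{k-1})e_1$ modulo boundaries. We get the series that has, for each $t\ge0$, a single coefficient $b$ at the place $(\lfloor t/k\rfloor\beta,t)$.

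If $\beta=0$, its sum over $\Lambda$ is the constant sequence $b$. If $\beta\ne0$, each summand is finitely supported in $t$, so the sum is zero in $\widehat\cA$. This is the definition of $\rho_\omega$. In a convergent phase we take any $c$ and sum over $\Lambda$ for each fixed $t\gg0$. The result is then $b$ for every $\beta$, which is the definition of the extended map.
\end{proof}

For generic $z$, Theorem~\ref{th:grr} lets us view the spaces $B^{\omega,c}(z)$ as a filtration of $B(z)$. The central charge of an elliptic brane $\xi\in B(z)^*$ on $[V/G]$ is the solution
\[
Z(\xi,F)(q^\chi z)=\langle\xi,\Psi_z(s^\chi F)\rangle .
\]
If $\xi$ depends meromorphically on $z\in E_G^\vee$, this is a meromorphic function on the whole K\"ahler torus.

\begin{Theorem}[Elliptic wall crossing]\label{th:wall}
Let $\omega_+$ be an orbifold phase, let $\omega_-$ be any phase, and let $z$ be generic.
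\begin{enumerate}
\item Let $\cE\in\sE_{\omega_+}(z)^*$, and let $\xi\in B(z)^*$ be any extension of the functional $\cE\circ\rho_{\omega_+}$ on $B^{\omega_+,0}(z)$. Then for every $F\in\bF$ there is an asymptotic expansion
\[
Z(\xi,F)\ \sim\ \langle\cE,I_{\omega_+}(F)\rangle\qquad\text{along }q^{t\omega_+}z,\quad t\to+\infty .
\]
\item If $\omega_+$ is convergent, then $I_{\omega_+}(F)$ extends meromorphically to $\cZ$, and
\[
I_{\omega_+}(F)=\rho_{\omega_+}\,\iota_{\omega_+}^{-1}\,\Psi(F).
\]
\item Let $\xi\in B(z)^*$ and $c\in\bQ$. The sequence $Z(\xi,F)(q^{t\omega_-}z)$ belongs to $\cA^{-c}$ for all $F$ if and only if $\xi$ vanishes on $B^{\omega_-,c'}(z)$ for all $c'>c$.
\end{enumerate}
\end{Theorem}

\begin{proof}
We begin with (3), and form $\bM$ in the phase $\omega_-$. By Lemma~\ref{lem:slopes}, the solutions of $\bM$ in germs of sequences form the dual space of $\Flat$. By Theorem~\ref{th:stokes}, the solution $Z(\xi,\cdot)$ corresponds to $\xi$. The solutions with values in $\cA^{-c}$ are flat germs of the dual module, whose slopes are $-c_j$. So they form a space of dimension $\#\{j:c_j\le c\}$. Each of them vanishes on $\Flat^{c'}$ for $c'>c$, because the pairing is a constant sequence in $\cA^{c'-c}$. By the dimension count they form the whole annihilator.

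For (1), form $\bM$ in the phase $\omega_+$. Since $\rho_{\omega_+}$ vanishes on $B^{\omega_+,c}$ for $c>0$, part (3) shows that $Z(\xi,\cdot)$ takes values in $\cA^0$. Consider the difference
\[
\delta=Z(\xi,\cdot)-\langle\cE,I_{\omega_+}\rangle:\ \bM\otimes\cA^0\to\widehat\cA .
\]
It takes $\sT$ to the shift, and it vanishes on $\Flat^0$ by Lemma~\ref{lem:higgs}. Suppose that $\delta\ne0$. Let $e_j$ be the first vector of the triangular basis of Section~\ref{sec:slopes} with $f=\delta(e_j)\ne0$. Then $f_{t+1}=\gamma_jq^{-2c_jt}f_t$, and comparing norms gives $c_j=0$. By Lemma~\ref{lem:slopes}, applied to the span of the earlier vectors, $\gamma_j^{-t}e_j$ can be corrected by an $\cA^0$-combination of these vectors to an element of $\Flat^0$. The value of $\delta$ on this element is $\gamma_j^{-t}f\ne0$, a contradiction.

For (2), write $[F]=\sum_jf_{j}\,m_j$ with flat germs $m_j$ and coefficients $f_j\in\cA$. For $t\gg0$, Theorem~\ref{th:stokes} and Lemma~\ref{lem:higgs} give
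\[
\Psi_z(s^{t\omega_+}F)=\sum_jf_{j,t}\,\iota_{\omega_+}(m_j),\qquad I_{\omega_+}(s^{t\omega_+}F)=\sum_jf_{j,t}\,\rho_{\omega_+}(m_j).
\]
So the identity holds at $q^{t\omega_+}z$ for every generic $z$ and all large $t$. Countably many translates of the set of these points cover almost all of $\cZ$, so this set is not contained in a proper analytic subset of the domain of convergence. That domain is connected, being logarithmically convex. The right hand side is meromorphic on $\cZ$ by Theorems~\ref{th:comparison} and~\ref{th:grr}. Hence the two sides agree.
\end{proof}

\begin{Corollary}\label{cor:ctc}
Let $\omega_\pm$ be orbifold phases, not necessarily adjacent, with $\Vac_{\omega_-}=\{0\}$. Then $\omega_-$ is convergent and $\rho_{\omega_-}$ is an isomorphism. Every central charge of $\cX_{\omega_+}$ is the asymptotic expansion of the analytic continuation of a central charge of $\cX_{\omega_-}$. If $\omega_+$ is convergent, then
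\[
I_{\omega_+}(F)=\mathsf U\,I_{\omega_-}(F)\quad\text{for all }F\in\bF,\qquad \mathsf U=\rho_{\omega_+}\,\iota_{\omega_+}^{-1}\,\iota_{\omega_-}\,\rho_{\omega_-}^{-1}.
\]
Here $\mathsf U:\sE_{\omega_-}\to\sE_{\omega_+}$ is a meromorphic map of vector bundles on $E_G^\vee$. It is invertible if also $\Vac_{\omega_+}=\{0\}$.
\end{Corollary}

\begin{proof}
We work in the phase $\omega_-$. Let $J$ be an anticone at $0$. By Lemma~\ref{lem:deform}, the inclusion $A_0\cap P_J\subset A_c\cap P_J$ is a homotopy equivalence for all $c<0$. If $\kappa(\lambda)>0$ for some $\lambda\in P_J$, then the closure of the ray through $\lambda$ lies in $A_c$ for $c\ll0$. It joins the isolated point $0$ of $A_0\cap P_J$ to a point of $A_\infty$, which is impossible. So $\omega_-$ is convergent.

The map $\rho_{\omega_-}$ is an isomorphism by Theorem~\ref{th:decomposition}. Hence $\Psi=\iota_{\omega_-}\rho_{\omega_-}^{-1}I_{\omega_-}$ by Theorem~\ref{th:wall}(2). The remaining statements follow from Theorem~\ref{th:wall} applied to $\omega_+$.
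\end{proof}

If $\kappa\equiv0$, an orbifold phase has no nonzero vacua. This happens for $V=V'\oplus V'^\vee$ with $\sum_jm_jR_j^2$ equal to the degree of $\theta(V')/\Delta$. In that case all nonempty orbifold phases are related by invertible matrices $\mathsf U$.

\section{Examples}

\subsection{Degree $r$ hypersurface in $\bP^{n-1}$}
Let $G=\bC^*$ act with weights $(1,\dots,1,-r)$, where $1$ is repeated $n$ times. Let $\ell=\sum_jm_jR_j^2\in\bZ$. Then $\kappa=(\ell-n)\lambda^2$ for $\lambda\ge0$, and $\kappa=(\ell-r^2)\lambda^2$ for $\lambda\le0$. Write $x_+=\max(x,0)$. Theorem~\ref{th:decomposition}, applied in the geometric phase and in the Landau--Ginzburg phase, gives
\[
\mathrm{rank}\,M=n+(\ell-n)_++(r^2-\ell)_+=r^2+(n-\ell)_++(\ell-r^2)_+ .
\]
In each sum the first term is the Higgs branch, and the other two are topological vacua on the two half-lines. Now take $R=V_+^\vee$ as in~\cite{AL}, so that $\ell=n$ and $\cL_z$ has degree $r^2$. Let the $a_i$ be general.

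If $n\ge r^2$, then $A_\infty=\{\pm\infty\}$, and $\cC(\oL,A_\infty)$ is the ideal generated by $\prod_i\theta(U_i)$, placed in degree one. By Serre duality, elliptic branes on $[V/G]$ are theta functions of degree $n$. The transpose of $\iota_+$ restricts them to $Ell_T(\cX_+)$. So Theorem~\ref{th:grr} becomes~\cite[Theorem 4.1]{AL}.

If $n<r^2$, then $A_\infty=\{+\infty\}$ and $B(z)=\sE_-(z)$. In the geometric phase, for $c\le0$ the set $A_c$ is the disjoint union of $A_\infty$ and an interval containing $0$. Hence $B^+(z)=H^0(E_H,\cL_z)$, and $\iota_+$ is the restriction to the $r^2$ points of $Ell_T(\cX_-)$. The Stokes filtration is
\[
0\to H^0(\cL_z\otimes\cI_{-1})\to H^0(\cL_z)\xrightarrow{\ \rho_+\ }\sE_+(z)\to0 .
\]
The first term consists of the theta functions that vanish at the $n$ points of $Ell_T(\cX_+)$. For the quintic it has dimension $20$ and slope $1/40$, and it belongs to the vacuum $\lambda=-1/20$.

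\subsection{Grassmannian flips}
Let $G=\mathrm{GL}_k$ with standard representation $S$, and let $V=S^{\oplus n}\oplus(S^\vee)^{\oplus m}$. The phases $\omega=\pm\det$ are total spaces of vector bundles over $Gr(k,n)$ and $Gr(k,m)$. Take $R=(\ell-k)S+\det S$ with $m<\ell<n$. As in~\cite{KLY}, the term $\det S$ cancels the cross terms of the roots, and
\[
\kappa(\lambda)=\sum_{\lambda_j>0}(\ell-n)\lambda_j^2+\sum_{\lambda_j<0}(\ell-m)\lambda_j^2 .
\]
This function is indefinite. In the phase $+$ the only vacuum is $0$. So $I_+$ is a convergent fundamental solution, of rank $\binom nk$.

In the phase $-$ the function $\kappa$ is positive on the nonzero effective classes. The coordinates of a vacuum take the values $0$, $1/(n-\ell)$ and $-1/(\ell-m)$, say $j_0$, $j_+$ and $j_-$ times. The bundle $\cL_z$ is the $k$-th external power of a line bundle on the elliptic curve, twisted by the sign character. The K\"unneth formula gives
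\[
\sE_{-,\lambda}\simeq{\textstyle\bigwedge^{j_0}}\bC^m\otimes{\textstyle\bigwedge^{j_+}}\bC^{n-\ell}\otimes{\textstyle\bigwedge^{j_-}}\bC^{\ell-m},\qquad h_-(\lambda)=\frac{j_+}{2(n-\ell)}-\frac{j_-}{2(\ell-m)} .
\]
In the last factor the classes have odd degree, and their Koszul sign cancels $\mathrm{or}_\lambda$. Thus the analytic continuation of the $I$-function of $\cX_+$ decomposes in the other phase with these slopes and multiplicities. The piece with $j_0=k$ has the $I$-function of $\cX_-$ as its asymptotic expansion.

\appendix
\section{Two analytic lemmas}

For a Banach space $\mathsf X$, let $\cO^{mod}(\mathsf X)$ be the following sheaf on $E_H$. Its sections over $U$ are the holomorphic maps $\pi^{-1}(U)\to\mathsf X$ that have polynomial growth on $H$, locally uniformly over $U$.

\begin{Lemma}\label{lem:gaga}
We have $H^0(E_H,\cO^{mod}(\mathsf X))=\bC[H]\otimes\mathsf X$, and the higher cohomology vanishes.
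\end{Lemma}

\begin{proof}
Write $s=e^{x+\sqrt{-1}\varphi}$. Consider the smooth $\mathsf X$-valued $(0,p)$-forms on $\pi^{-1}(U)$ with the following property: locally on $U$ there is $n$ such that every derivative in $(x,\varphi)$ is $O(e^{n|x|})$. They form fine sheaves on $E_H$. The Dolbeault homotopy on a polydisk is a continuous linear operator, and we can apply it on all sheets at once. So these sheaves resolve $\cO^{mod}(\mathsf X)$.

By compactness, a global section has a single exponent $n$. Expand it in a Fourier series $\sum_\mu f_\mu(x)e^{\sqrt{-1}\mu\varphi}$. In each of the weighted norms the coefficients decrease rapidly in $\mu$. Up to a constant factor, $\bar\partial$ acts on $f_\mu$ as $d-\mu\wedge$ on differential forms in $x$.

For $|\mu|>n+1$, put $v=\mu/|\mu|$. The operator
\[
f\ \mapsto\ -\int_0^\infty e^{-|\mu|\tau}\,(i_vf)(x+\tau v)\,d\tau
\]
is a contracting homotopy for $d-\mu\wedge$, and it is bounded uniformly in $\mu$. For the finitely many remaining $\mu$, we apply the radial homotopy of the Poincar\'e lemma to $e^{-\mu x}f_\mu$. It preserves exponential growth, possibly with a larger $n$. So the only cohomology is in degree $0$, and it consists of the finite sums of monomials $s^\mu$ with coefficients in $\mathsf X$.
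\end{proof}

The next lemma is the deformation lemma of Morse theory. It needs a proof because $h_\omega$ is not proper.

\begin{Lemma}\label{lem:deform}
Assume that $\Vac_\omega$ is finite and that no vacuum has $c<h_\omega<c'$. Let $\Sigma=\Vac_\omega\cap\{h_\omega=c\}$. Then for every $J$, the set $A_{c'}\cap P_J$ is a deformation retract of $(A_c\cap P_J)\setminus\Sigma$.
\end{Lemma}

\begin{proof}
Write $h=h_\omega$, and put $\nu(\lambda)=\dist\big(\omega_\lambda,\Cone(D_i:i\in J_\lambda)\big)$. On a face of the arrangement the cone is fixed and $\omega_\lambda$ is an affine function of $\lambda$. The points of the closed face where $\omega_\lambda$ lies in this cone form a polyhedron that consists of vacua. If this polyhedron is empty, $\nu$ is bounded below on the face by a positive constant, because disjoint polyhedra are at positive distance. Otherwise Hoffman's bound applies. Hence for some $\epsilon>0$
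\[
\nu(\lambda)\ge\epsilon\min\big(1,\dist(\lambda,\Vac_\omega)\big).
\]
We can therefore choose a smooth proper function $\psi\ge0$ with zero set $\Vac_\omega$ and with $|d\psi|\le\nu/2$. Indeed, take a small multiple of a function that equals the squared distance near the vacua and equals $|\lambda|$ near infinity. For $0<\eta\le1$ put $g_\eta=h+\eta\psi$.

Let $\lambda\notin\Vac_\omega$. The unit vector $v$ that points from $\omega_\lambda$ to the nearest point of the cone satisfies $D_i(v)\ge0$ for $i\in J_\lambda$, and $dh(v)=\nu(\lambda)$. A partition of unity gives a bounded smooth vector field on $\Lambda_\bR\setminus\Vac_\omega$. Its forward flow preserves every $P_i$ and strictly increases $h$ and all the $g_\eta$.

Let $Y=A_c\cap P_J$. On $Y\cap\Lambda_\bR$ the function $g_\eta$ is proper and at least $c$, and it equals $c$ exactly at the points of $\Sigma$. For small $\eta$ put $Y_\eta=Y\setminus\{g_\eta<c'-\eta\}$. The set $Y\cap\{g_\eta\le c'-\eta\}$ is a compact subset of $\Lambda_\bR$ and contains no vacua outside $\Sigma$. So the flow retracts $Y\setminus\Sigma$ onto $Y_\eta$.

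As $\eta\to0$, the compact sets $Y_\eta$ decrease to $A_{c'}\cap P_J$. This set is semialgebraic, so it is a deformation retract of a neighborhood in $Y\setminus\Sigma$. The neighborhood contains $Y_\eta$ for small $\eta$. Composing the two deformations proves the lemma.
\end{proof}

\end{document}
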